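\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}
\newtheorem{fact}{Fact}
\newcommand{\tO}{\tilde O}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal D}

\title{Computing Shortest Paths through Weighted Regions\\ in Near-Cubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a planar triangulation with $n$ vertices, integer coordinates bounded by $N$, and face weights in $[1,W]\cup\{\infty\}$, we present a randomized algorithm that computes $(1+\eps)$-approximate weighted shortest paths from one vertex to all others in $O(n^3\log^{O(1)}(nNW/\eps))$ time. Lengths may be measured in the Euclidean or the $L_1$ metric. For the Euclidean problem, the previous algorithms with polylogarithmic dependence on $N$, $W$ and $1/\eps$ have the factor $n^8$ (Mitchell and Papadimitriou, 1991) or $n^5$ (Inkulu and Kapoor, 2015) in place of $n^3$. Our bound is also below the $\Omega(n^4)$ worst-case size of the shortest path map. One ingredient is a data structure of near-linear size that evaluates, in polylogarithmic time, shortest paths through a fixed sequence of refracting triangles.
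\end{abstract}

\section{Introduction}

Shortest paths among polygonal obstacles in the plane can now be computed in optimal time. The standard generalization, in which a region has a price instead of being simply free or forbidden, is much less well understood. In the \emph{weighted region problem} we are given a triangulation with $n$ vertices whose coordinates are integers in $[0,N]$. Each face $f$ has a weight $w(f)\in[1,W]\cup\{\infty\}$, and the faces of infinite weight are obstacles. A segment in $f$ costs $w(f)$ times its length, and a segment along an edge pays the smaller of the two adjacent weights. The distance $d(s,t)$ is the infimum of the costs of polygonal $s$-$t$ paths. Given vertices $s,t$ and $\eps\in(0,1)$, the task is to find a path of cost at most $(1+\eps)d(s,t)$.

Lengths are measured by a norm $\|\cdot\|$, which is either the Euclidean norm or the $L_1$ norm. We put $\Lambda=nNW/\eps$. The notation $\tO(\cdot)$ hides factors polynomial in $\log\Lambda$, and \emph{with high probability} means with probability at least $1-\Lambda^{-c}$ for any desired constant $c$. Running times count arithmetic operations.

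\subsection{Previous Work}

For $h$ obstacles and a single finite weight, the continuous Dijkstra method takes $O(n\log n)$ time in the $L_1$ metric \cite{Mit92} and in the Euclidean metric \cite{HS99}. Chen and Wang \cite{CW12} showed that the $L_1$ problem is no harder than triangulating the free space. They left open an $O(n+h\log h)$ bound for triangulation and for the Euclidean problem. Wang \cite{Wang23} and Chan \cite{Chan26} have since settled both questions. Weighted regions in the $L_1$ metric admit a near-linear algorithm if all boundaries are axis-parallel \cite{CKT00}.

Mitchell and Papadimitriou \cite{MP91} introduced the general Euclidean problem and solved it in $O(n^8\log\Lambda)$ time. They showed that shortest paths obey Snell's law, may be critically reflected along an edge, and can have $\Theta(n^2)$ segments. Their algorithm builds a shortest path map, that is, a partition of every edge into intervals of optimality, and they gave an $\Omega(n^4)$ lower bound on the number of events in its construction. Inkulu and Kapoor reduced the time to $\tO(n^6)$ \cite{IK10} and then to $O(n^5\log^2\Lambda)$ \cite{IK15}. We know of no better bound that is polynomial in the input size and $\log(1/\eps)$.

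Many other algorithms discretize the subdivision \cite{AMS05,SR06,CNVW08,CJV15}. They can be near-linear in $n$, but their running times are polynomial in $1/\eps$ and usually also in $N$, $W$ or an angle parameter. Exact Euclidean solutions cannot be expressed by radicals, even for two weights \cite{DGMOS14,BESS26}.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
For the Euclidean and the $L_1$ weighted region problem, there is a randomized algorithm that runs in $\tO(n^3)$ time and, with high probability, computes $d(s,t)$ within a factor $1\pm\eps$ for all vertices $t$. For any $t$, a path of cost at most $(1+\eps)d(s,t)$ can then be reported in $\tO(n^2)$ time.
\end{theorem}

No assumption is made on angles or on general position. The algorithm does not build a shortest path map, and this is how it avoids the $\Omega(n^4)$ bound. The hidden power of $\log\Lambda$ is a large constant that we have not tried to reduce.

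\section{An Overview of Our Approach}

The bound $n^4$ has a simple explanation. The $n$ vertices can emit $n^2$ critically reflected beams of parallel rays, and each beam can cross $n^2$ edges. We therefore move a beam across many edges in one operation.

Section~\ref{sec:sleeve} treats a fixed sequence of triangles, called a sleeve. Chen and Wang \cite{CW12} replace a convex obstacle by its four extreme points. In a similar spirit, we show that a sleeve is determined by the distance functions of its four corners. Each of these can be stored as a near-linear number of polynomial pieces. The resulting structure plays the role of the hourglass of Guibas and Hershberger \cite{GH89}. Its analysis uses the bounded distortion argument of one-dimensional dynamics \cite{MS93}.

Section~\ref{sec:structure} studies the optimal path. We charge tiny random tolls, which make its combinatorial type unique by a margin, as in the isolation lemma \cite{MVV87,KS01}. Numerical errors then cannot mislead the algorithm. We also prove that, although the path may cross $n^2$ edges, its edge sequence consists of only $\tO(n)$ pieces of edge sequences of horizontal and vertical lines. These pieces can be preprocessed.

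Section~\ref{sec:alg} gives the algorithm. It prunes paths by the ``one angle, one split'' rule of Chen and Han \cite{CH96}. Paths that have not been reflected since their last vertex advance one edge at a time; there are $O(n)$ families of them, and they make $\tO(n^2)$ moves. Beams guess their future edges by the halving rule of online prediction \cite{Lit88} and jump ahead; there are $\tO(n^2)$ of them, and they make $\tO(n)$ moves. Both products are $\tO(n^3)$.

\section{Shortest Paths in a Sleeve}\label{sec:sleeve}

\subsection{Notation and Observations}

A \emph{step} is a passage through a face of finite weight from one of its edges to another. A \emph{sleeve} is a string of steps in which each step starts by crossing the edge where the previous one ended. Consider a sleeve of $k$ steps, with edges $e_0,\dots,e_k$ and face weights $w_1,\dots,w_k$. Edges may repeat.

We \emph{trim} every edge by removing a length $\mu=\Lambda^{-O(1)}$ at each end; $\mu$ is fixed in Section~\ref{sec:structure}. Let $L_i$ and $R_i$ be the left and right ends of the trimmed edge $e_i$, as seen when crossing it, and let $t_i$ be the unit vector from $L_i$ towards $R_i$. We identify the point $L_i+x_it_i$ with the number $x_i$. A \emph{route} $x=(x_0,\dots,x_k)$ chooses a point on every trimmed edge, and $c(x)$ is the weighted length of the resulting chain. The route has a \emph{contact} at $i$ if $x_i$ is $L_i$ or $R_i$. Because of the trimming, the length of each segment and its angles with both edges are at least $\Lambda^{-O(1)}$.

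Let $F(x,y)$ be the least cost of a route from $x\in e_0$ to $y\in e_k$. The functions $c$ and $F$ are convex, and $F$ is $W$-Lipschitz in each argument. If four points lie on the boundary of a triangle, the two crossing segments are in total at least as long as two opposite sides of their quadrilateral. This \emph{quadrangle inequality} gives the following, where $\wedge$ and $\vee$ denote coordinatewise minimum and maximum.

\begin{observation}\label{obs:sub}
For any two routes, $c(x\wedge x')+c(x\vee x')\le c(x)+c(x')$.
\end{observation}

The next observation is Snell's law.

\begin{observation}\label{obs:snell}
Suppose that a route through the first $j\ge1$ steps minimizes $px_0+c(x)$ for fixed $x_j$ and has no contact before $j$. Then there are subgradients $u_i$ of $w_i\|\cdot\|$ at its segments with $u_1\cdot t_0=p$ and $u_{i+1}\cdot t_i=u_i\cdot t_i$. The vector $u_i=u_i(p)$ depends only on $p$ and rotates monotonically with $p$. The minimum equals
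\begin{equation}\label{eq:snell}
\sum_{i=1}^j u_i(p)\cdot(L_i-L_{i-1})+x_j\,u_j(p)\cdot t_j ,
\end{equation}
and $u_j(p)\cdot t_j$ is a subgradient of the minimum as a function of $x_j$.
\end{observation}

Indeed, the equations are the first-order conditions. The subgradients at vectors that cross both $e_{i-1}$ and $e_i$ forwards form an arc of the boundary of the dual ball, and both $u\cdot t_{i-1}$ and $u\cdot t_i$ are strictly increasing along it. So $u_i\cdot t_{i-1}$ determines $u_i$ monotonically. Formula \eqref{eq:snell} follows by writing the cost of each segment as its inner product with $u_i$.

For $Z\in\{L,R\}$ define the concave functions
\[
\alpha_Z(p)=\min_x\,[px+F(x,Z_k)],\qquad \beta_Z(q)=\min_y\,[F(Z_0,y)+qy],
\]
and let $G(p,q)=\min_{x,y}[px+F(x,y)+qy]$. By convex duality,
\begin{equation}\label{eq:dual}
F(x,y)=\max_{|p|,|q|\le W}\,[G(p,q)-px-qy].
\end{equation}
The following lemma is the key property of a sleeve.

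\begin{lemma}\label{lem:four}
$G(p,q)=\min_{Z\in\{L,R\}}\,[\alpha_Z(p)+\beta_Z(q)-F(Z_0,Z_k)]$.
\end{lemma}
\begin{proof}
Observation~\ref{obs:sub} gives $F(x,y)+F(Z_0,Z_k)\le F(x,Z_k)+F(Z_0,y)$, which proves ``$\le$''.

Now take a route $\gamma$ that attains $G(p,q)$. If it has no contact, slide its first point and move the other points so that all segments stay parallel to themselves. The objective is affine in the displacement and hence constant. We may therefore assume that $\gamma$ has a contact, say at $L_i$. Let $\gamma'$ be an optimal route from $L_0$ to $L_k$. By Observation~\ref{obs:sub}, $\gamma\wedge\gamma'$ is also one, and it passes through $L_i$. Exchanging the parts of $\gamma$ and $\gamma\wedge\gamma'$ after $L_i$ gives $\alpha_L(p)+\beta_L(q)\le G(p,q)+F(L_0,L_k)$.
\end{proof}

\subsection{Building the Data Structure}

We use the following result of Belloni, Liang, Narayanan and Rakhlin \cite{BLNR15}, with the success probability amplified by repetition.

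\begin{fact}\label{fact:opt}
Let a convex $\Lambda^{O(1)}$-Lipschitz function on $[0,1]^d$ be given by an oracle with additive error $\delta_0$. With high probability, a point whose value is within $O(d\delta_0)$ of the minimum can be found in time polynomial in $d$ and $\log(\Lambda/\delta_0)$.
\end{fact}

Put a balanced binary tree on the steps of a sleeve, and call the subsleeves at its nodes \emph{canonical}. Every subsleeve consists of $O(\log k)$ canonical ones. Once their functions $F$ can be evaluated, Fact~\ref{fact:opt} solves any minimization over routes with $O(1)$ prescribed or distinguished points, using $O(\log k)$ variables.

\begin{theorem}\label{thm:sleeve}
Let $k\le\Lambda^{O(1)}$ and $\delta=\Lambda^{-O(1)}$. Given the structures of its proper canonical subsleeves, we can build a structure for a sleeve of $k$ steps in $\tO(k)$ time. With high probability, it answers the following queries in $\tO(1)$ time.
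\begin{enumerate}
\item Evaluate $F(x,y)$ with error at most $\delta$.
\item Given $Z\in\{L,R\}$ and $|p|\le2W$, return an index $j=j_Z(p)\le k$ such that some route through $Z_j$ attains $\alpha_Z(p)$ within $\delta$, and no route through $Z_i$ with $i<j$ attains it exactly.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:four}, \eqref{eq:dual} and Fact~\ref{fact:opt}, the first query reduces to tabulating $\alpha_L,\alpha_R,\beta_L,\beta_R$ on $[-2W,2W]$. By symmetry we consider only $\alpha=\alpha_L$. Let $B=C\log^2\Lambda$ for a large constant $C$. All searches over $p$ use a grid of spacing $2^{-B}$. Let $\delta_0$ bound the error of the minimizations done with the proper subsleeves (single steps are evaluated directly), as well as the change of their values between adjacent grid points.

\emph{Contacts.} For $i<k$, let $\kappa_i^Z(p)$ be the increase of $\alpha(p)$ caused by forcing the route through $Z_i$. By Observation~\ref{obs:sub}, $\kappa^L_i$ is nonincreasing and $\kappa_i^R$ is nondecreasing. Put $\delta_i'=20(k-i+1)\delta_0$. By binary search, split the range of $p$ into a \emph{cheap} side, where $\kappa_i^Z\le\delta_i'+5\delta_0$, and another side, where $\kappa_i^Z\ge\delta_i'-5\delta_0>0$. One side may be empty. The pair $(k,L)$ is always cheap. We let $j_L(p)$ be the least $i$ for which $(i,L)$ is cheap.

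These searches create $O(k)$ breakpoints. On an interval between consecutive breakpoints, let $(j,Z)$ be a cheap pair with $j$ least. Every pair with a smaller index has a strictly larger $\kappa$. Hence a best route through $Z_j$ has no contact before $j$, and neither does an unforced optimal route. On this interval, $\alpha$ is therefore within $O(k\delta_0)$ of a constant plus the expression \eqref{eq:snell} with $x_j=Z_j$. (If $j=0$, it is that close to an affine function.)

\emph{The $L_1$ norm.} Each $u_i(p)$ moves monotonically along a square, so it passes at most four corners. Between the $O(k)$ values of $p$ at which this happens, \eqref{eq:snell} is affine. Bisect the range recursively. Stop at an interval if it has grid length, or if the computed value at its midpoint is within a suitable $O(k\delta_0)$ of the chord. By concavity the chords approximate $\alpha$ within $O(k\delta_0)$. Only intervals containing one of the $O(k)$ special values are bisected, so there are $O(kB)$ pieces.

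\emph{The Euclidean norm.} Here the optimal route is unique and continuous in $p$, since any two optimal routes have parallel segments and the same last point. Consider the $2k$ angles $\theta$ between its segments and the normals of their two edges. Each is monotone in $p$. Indeed, the values of $p$ with a contact before the segment form at most two closed rays. On each ray one contact persists, so the segment does not move, and between the rays Observation~\ref{obs:snell} applies.

Measure angles by $\psi(\theta)=\int_0^\theta d\theta'/\cos\theta'$, which has range $O(\log\Lambda)$. If a segment of length $\ell$ deviates from the optimal direction by an angle $\varphi$, the first-order conditions show that the route costs at least $\ell(1-\cos\varphi)$ more than the optimum. So each $\psi$ can be computed with error $\Lambda^{O(1)}\sqrt{\delta_0}$, which is negligible compared with $1/k$.

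Let $c_0$ be a small constant. For each angle, choose as thresholds an arithmetic progression of $\psi$-values with difference $c_0/(20B)$ and an independent uniform offset. For each threshold, find by binary search two adjacent grid points whose computed values straddle it, if the ends of the range do, and add both as breakpoints. There are now $\tO(k)$ breakpoints. Fix a grid interval on which the $2k$ values $\psi$ vary by more than $c_0$ in total. The probability that all their ranges, shrunk by the computation error, avoid the thresholds is at most $e^{-10B}$. By a union bound, with high probability every interval $J$ between consecutive breakpoints either has grid length, and needs only a constant approximation, or has total variation at most $c_0$.

We claim that in the latter case \eqref{eq:snell} is analytic and bounded by $\Lambda^{O(1)}$ on the complex disk $U$ of radius $2|J|$ about the midpoint of $J$. The angles of the first $j$ segments are obtained from $p$ by composing affine maps with maps $g\in\{\sin,\arcsin\}$. Suppose that $g$ converts between $\theta$ and $\sin\theta$ when $p$ is the midpoint. Put $\rho_g=\cos\theta/10$ if $g=\sin$, and $\rho_g=\cos^2\theta/10$ if $g=\arcsin$. On the disk of radius $\rho_g$ about its argument, $g$ is analytic and $|g''/g'|\le1/\rho_g$. Let $J_g$ be the range of that argument for $p\in J$. Since $d\psi=d\theta/\cos\theta=d(\sin\theta)/\cos^2\theta$, we have $\sum_g|J_g|/\rho_g=O(c_0)$.

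Let $H$ be the composition of the maps preceding $g$, and assume inductively that $\log H'$ varies by at most $\ln2$ on $U$. Then $|H'|\le2|J_g|/|J|$ on $U$, so $H(U)$ lies within distance $4|J_g|\le\rho_g$ of the image of the midpoint. Composing with $g$ adds at most $8|J_g|/\rho_g$ to the variation. These additions sum to less than $\ln2$ for small $c_0$. This completes the induction and proves the claim.

Consequently, interpolation at $O(B)$ Chebyshev points of $J$ reproduces \eqref{eq:snell} within $2^{-B}$, and it magnifies errors in the data by $O(\log B)$ \cite{Tre13}. We interpolate the computed values of $\alpha$.

\emph{Errors.} For both norms, one level of the tree multiplies the error by $(kB)^{O(1)}$, and the initial error is $\Lambda^{O(1)}2^{-B}$. There are $O(\log\Lambda)$ levels, so the final error is at most $\delta$ if $C$ is large.
\end{proof}

The second query lets us detect all contacts with four tests.

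\begin{lemma}\label{lem:cert}
Let $\phi$ be affine with slope $p$ on $I=[a_1,a_2]\subseteq e_0$, where $|p|\le 2W$, and let $y$ be interior to the trimmed edge $e_k$. Consider minimizing $\phi(x_0)+c(x)$ over routes from $I$ to $y$. If a minimizer has a contact or starts at an end of $I$, then forcing the route through one of $a_1$, $L_{j_L(p)}$, $a_2$, $R_{j_R(p)}$ raises the minimum by at most $\delta$.
\end{lemma}
\begin{proof}
We may assume that the minimizer $\gamma$ starts in the interior of $I$ and passes through $L_i$. By convexity, $\gamma$ remains optimal without the constraint $x_0\in I$. If $\gamma'$ attains $\alpha_L(p)$, then so does $\gamma\wedge\gamma'$, which passes through $L_i$. Hence $j=j_L(p)\le i$.

Let $\gamma''$ pass through $L_j$ and attain $\alpha_L(p)$ within $\delta$. Then $\gamma\wedge\gamma''$ has the same properties and also passes through $L_i$. Substituting its part before $L_i$ into $\gamma$ gives a route to $y$ through $L_j$ with excess at most $\delta$. If this route starts to the left of $I$, a convex combination of it with $\gamma$ starts at $a_1$ and also has excess at most $\delta$.
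\end{proof}

\section{Shortest Paths in a Weighted Subdivision}\label{sec:structure}

\subsection{Preliminaries}

Enclose the input in a large triangle and fill the gap with faces of infinite weight. The graph of edges is then a maximal planar graph, so it is $3$-connected. Fix a vertex $t\ne s$ that is reachable from $s$. Then $d(s,t)\ge1$, so additive error $\eps$ suffices.

A \emph{walk} is a chain of segments, called \emph{links}, each assigned to a face of finite weight and having both ends on its boundary. Each end of a link is a \emph{joint}, declared to be either a \emph{vertex joint} or an \emph{edge joint}. The two links at an edge joint are assigned to the two different faces of that edge. Every polygonal path can be straightened into a walk without increasing its weighted length.

A \emph{leg} is the part of a walk between consecutive vertex joints. A link between two edge joints on the same edge is a \emph{reflection}. It turns clockwise or counterclockwise, according to its direction along the edge. The \emph{type} of a walk is its sequence of vertices, edges and faces, together with the sense of each reflection.

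Put $\eta=\eps/(Cn^2\log^2\Lambda)$ for a large constant $C$, and $\mu=\eta/(10W)$. The \emph{cost} of a walk is its weighted length plus the following tolls, drawn independently and uniformly:
\begin{itemize}
\item $r_e\in[5\eta,6\eta]$ for each edge joint on $e$;
\item $r_{v,f}\in[\eta,2\eta]$ for each end, at a vertex joint $v$, of a link in $f$;
\item $\zeta\in[0,\Delta_1/10]$ for each clockwise reflection.
\end{itemize}
Let $\pi^*$ be an $s$-$t$ walk of least cost $\OPT$. A walk of cost at most $\OPT+\eta$ has at most $K=\Lambda^{O(1)}$ joints. We put $\Delta_1=\eta/(K^2\Lambda^{C})$ and $\Delta=\Delta_1/(K^2\Lambda^{C})$.

If a link $PQ$ and a later link $P'Q'$ are assigned to the same face, we can \emph{shortcut} the walk by the link $PQ'$. This saves at least $\eta$ in tolls. Part (c) of the next lemma is a version of \cite[Lemma 3.7]{MP91}.

\begin{lemma}\label{lem:basic}
In an $s$-$t$ walk of cost at most $\OPT+\eta/2$,
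(a) every edge joint is interior to its trimmed edge,
(b) no vertex is visited twice and links assigned to the same face are disjoint, and
(c) every leg has at most one reflection.
\end{lemma}
\begin{proof}
Turning an edge joint within distance $\mu$ of a vertex into a vertex joint saves at least $\eta-2\mu W>\eta/2$. This proves (a). Removing a loop at a vertex, or shortcutting two intersecting links, saves at least $\eta$. This proves (b).

For (c), take a cheapest walk of the same type. If a leg has two reflections, slide the part between them, keeping its links parallel to themselves. The cost is affine in the displacement and hence constant. Eventually a joint reaches the end of a trimmed edge or a reflection shrinks to a point, contradicting (a) or (b).
\end{proof}

\subsection{Uniqueness of the Optimal Type}

\begin{lemma}\label{lem:unique}
With high probability, all $s$-$t$ walks of cost at most $\OPT+\Delta$ have the same type.
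\end{lemma}
\begin{proof}
Fix all tolls except one, $r$. Let $m_i$ be the least cost, not counting $r$, of a walk that pays $r$ exactly $i$ times. If walks with counts $i\ne j$ are both within $\Delta'$ of optimal, then $|m_i+ir-m_j-jr|\le\Delta'$. This confines $r$ to one of $K^2$ intervals of length $2\Delta'$. So, with high probability:
\begin{itemize}
\item[(i)] all walks within $\Delta_1$ of optimal pay each $r_e$ and each $r_{v,f}$ equally often;
\item[(ii)] all walks within $4\Delta$ of optimal have equally many clockwise reflections.
\end{itemize}

Let $\pi$ and $\pi'$ be within $\Delta$ of optimal. Perturb them so that their edge joints are distinct and they are within $2\Delta$ of optimal. Draw each face as a disk and each link as a chord. By Lemma~\ref{lem:basic} both walks become simple curves. They meet only at common vertex joints, at crossings of links, or in a common link between two vertices. At a meeting point we can switch between the walks and straighten the links involved. This does not increase the total length and preserves the tolls other than $\zeta$.

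The meeting points occur in the same order on both walks. Otherwise, switching would give two $s$-$t$ walks that together omit a toll of at least $\eta$, and one of them would be cheaper than $\OPT$. By (i) the walks visit the same vertices, so their legs correspond. Exchanging a pair of corresponding legs and applying (ii) shows that the two legs have equally many clockwise reflections.

Let $A\subset\pi$ and $A'\subset\pi'$ be the parts between consecutive meeting points $y$ and $y'$. Unless they are the same link, they bound an open disk $\Omega$. Exchanging $A$ and $A'$ gives walks within $4\Delta+4\zeta\le\Delta_1$ of optimal. By (i), $A$ and $A'$ cross every edge equally often, so $\partial\Omega$ crosses every edge an even number of times. The graph of edges remains connected after deleting $y$ and $y'$, and the corners of the enclosing triangle are outside $\Omega$. Hence all vertices other than $y,y'$ are outside $\Omega$.

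If $y$ is a vertex, then by (i) both $A$ and $A'$ leave it in the same face. All edges at $y$ thus start on the same side of $\partial\Omega$, and by parity this is the outside. The same holds at $y'$. The edges therefore meet $\Omega$ in chords whose ends are the joints of $A$ and $A'$. By the equal counts, there are as many chords with both ends on $A$ as with both ends on $A'$.

Suppose there are such chords. An innermost one on $A$ cuts off a reflection of $A$ with $\Omega$ on its inner side, and likewise for $A'$. These two reflections have opposite senses. Since they are the only reflections in corresponding legs, this is a contradiction. So every chord joins $A$ to $A'$, and $A$ and $A'$ cross the same edges in the same order. Thus $\pi$ and $\pi'$ have the same type.
\end{proof}

\subsection{Decomposing the Optimal Walk}

The horizontal and vertical lines that avoid the vertices have $O(n)$ distinct sequences of steps. Take these sequences in both directions, break them at obstacles, and add every single step. Call the resulting strings \emph{base strings}; their total length is $O(n^2)$. The \emph{dictionary} $\calD$ consists of their substrings, which we call \emph{words}. A word has fewer than $2n$ steps.

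\begin{observation}\label{obs:line}
(a) If an axis-parallel line crosses every edge of a sleeve, then the sleeve is a word.
(b) Suppose that every edge in some set comes within Euclidean distance $r/10$ of a point $o$ and has no endpoint closer than $r$ to $o$. Then some axis-parallel line crosses all these edges.
\end{observation}

For (a), the line passes through each face of the sleeve between the two edges of its step. For (b), two of the edges cannot cross within distance $r$ of $o$, so the sine of their angle is at most $1/5$. One axis direction therefore makes an angle of more than $30^\circ$ with all of them, and the line through $o$ in that direction crosses them all.

A \emph{run} of $\pi^*$ is a maximal string of consecutive steps. By Lemma~\ref{lem:basic}, there are at most $2n$ runs.

\begin{lemma}\label{lem:parse}
The runs of $\pi^*$ can be cut into $O(n\log^2\Lambda)$ words in total. In particular, $\pi^*$ has $O(n^2\log^2\Lambda)$ links.
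\end{lemma}
\begin{proof}
Distances in this proof are Euclidean. Start at the first joint $o$ of a run and follow $\pi^*$. Let $\ell$ be the length travelled, and let $r$ be the least distance from $o$ to an endpoint of an edge met so far, including the edge of $o$. Stop as soon as $\ell\ge r/100$, and call the part travelled a \emph{piece}. Start again from the first joint at or after the stopping point. By Observation~\ref{obs:line}, the edges met before a stop, or before the end of the run, form a word. Consecutive such words are joined by a single step. It remains to count the pieces.

Consider a piece of length $\ell$. The edges it meets before its stop have no endpoint closer than $100\ell$ to $o$. On the other hand, it traverses a face $f$ with a vertex $v$ within $100\ell$ of $o$. Classify the piece by $(v,f)$, by $a=\lfloor\log_2\ell\rfloor$, by the integer $b$ such that its cheapest face has weight in $[2^b,2^{b+1})$, and by the cell containing $o$ in a grid of side $2^a$. Given $v$ and $a$ there are $O(1)$ possible cells, and $\ell$ lies between $\Lambda^{-O(1)}$ and $O(N)$. So there are $O(n\log^2\Lambda)$ classes.

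Fix a class. By Observation~\ref{obs:line}(b), applied at the center of the cell with $r=99\cdot2^a$, one line crosses all edges that its pieces meet before their stops. The faces traversed by a piece form an interval of the faces along this line. The interval contains $f$ and a face of weight less than $2^{b+1}$. Hence it contains one of the at most two such faces that are nearest to $f$ along the line, one in each direction.

Suppose that $M$ pieces of the class traverse the same one of these faces. A shortcut from the first to the last costs $O(2^{a+b})$ and skips $M-2$ pieces, each of cost at least $2^{a+b}$. Therefore $M=O(1)$.
\end{proof}

\begin{corollary}\label{cor:opt}
$d(s,t)\le\OPT\le d(s,t)+\eps/2$.
\end{corollary}
\begin{proof}
Let $V(\theta)$ be the optimum when all tolls are multiplied by $\theta\in(0,1]$. Then $V(\theta)\to d(s,t)$ as $\theta\to0$. Lemma~\ref{lem:parse} holds for the scaled tolls with $\Lambda/\theta$ in place of $\Lambda$. Evaluating the optimal walk for $\theta/2$ with the tolls for $\theta$ gives $V(\theta)-V(\theta/2)=O(\theta\eta n^2\log^2(\Lambda/\theta))$. Sum over $\theta=1,\frac12,\frac14,\dots$.
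\end{proof}

After a reflection, $\pi^*$ may recross the edges it has just crossed. Let the reflection go from $p_0$ to $q_0$ on an edge $e_0$ and be assigned to the face $f_0$. Let $p_1,p_2,\dots$ be the preceding joints in reverse order, and $q_1,q_2,\dots$ the following joints. Take $k$ maximal such that $p_i$ and $q_i$ are edge joints on a common edge $e_i$ for all $i\le k$. The sleeve $e_0,\dots,e_k$ is the \emph{stem} of the reflection. Let $f_1,\dots,f_k$ be its faces, and let $f_{k+1}$ be the face beyond $e_k$, in which the two parts separate.

\begin{lemma}\label{lem:stem}
The faces $f_1,\dots,f_{k+1}$ are strictly heavier than $f_0$, and the stem consists of $O(\log\Lambda)$ words.
\end{lemma}
\begin{proof}
Let $g_i=\|p_i-q_i\|$, and let $c_i$ be the weighted length of $\pi^*$ from $p_i$ to $q_i$. Since a shortcut in $f_{i+1}$ does not improve $\pi^*$,
\begin{equation}\label{eq:gap}
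c_i+\eta\le w(f_{i+1})\,g_i .
\end{equation}
If some $f_j$ with $j\ge1$ were cheapest among $f_0,\dots,f_{k+1}$, then $c_{j-1}\ge w(f_j)g_{j-1}$, contradicting \eqref{eq:gap}. Also, $c_0\ge g_0\ge\eta/W$.

Let $m_i=\min_{j>i}w(f_j)$, attained at $f_j$. The two parts of $\pi^*$ between $e_i$ and $e_{j-1}$ have total length at most $(c_{j-1}-c_i)/m_i$. By \eqref{eq:gap},
\[
g_i\ge g_{j-1}-(c_{j-1}-c_i)/m_i\ge c_i/m_i .
\]
So if $i<i'$ and $c_{i'}\le1.1c_i$, the two parts between $e_i$ and $e_{i'}$ have total length at most $g_i/10$. In one coordinate, $p_i$ and $q_i$ differ by at least $g_i/2$. The axis-parallel line halfway between them separates the two parts and crosses $e_i,\dots,e_{i'}$, so these edges form a word. Finally, $c_i$ can grow by a factor $1.1$ only $O(\log\Lambda)$ times.
\end{proof}

\section{The Algorithm}\label{sec:alg}

\subsection{Preliminaries and Preprocessing}

We draw the tolls and build the structures of Theorem~\ref{thm:sleeve} for all base strings. This gives $O(n^2)$ \emph{canonical words}, and every word consists of $O(\log n)$ of them. We also store the $O(n^3)$ words in tries, one for each directed first edge, and in a hash table.

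The algorithm runs for $R=Cn^2\log^4\Lambda$ \emph{rounds}. Every minimization is done with error at most $\delta$, and every number computed depends on a chain of $\tO(R)$ of them. Let $E=\tO(R\delta)$ bound the error accumulated along such a chain, and put $\tau=10E$. We choose $\delta=\Lambda^{-O(1)}$ so small that $\tO(R)\cdot\tau$ is much less than $\Delta$.

The algorithm creates \emph{nodes} of two kinds, \emph{waves} and \emph{beams}. A node $X$ has a \emph{history}, which is the type of a walk from $s$ that ends by crossing the \emph{current edge} of $X$. The last part of the history is represented by a \emph{tail}. The tail consists of a \emph{root} vertex with a numerical \emph{label}, a first link from the root to an edge, and a sleeve. For a wave, the root is the last vertex joint of the history. For a beam it is an artificial root, defined below. A node whose next face is an obstacle is discarded.

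A \emph{nominal walk} of $X$ starts at the root, follows the tail with joints on the trimmed edges, and may then continue in any way. Its \emph{nominal cost} is the label plus its cost. Let $D_X(y)$ be the least nominal cost of reaching the point $y$ of the current edge along the tail. This function is convex and $W$-Lipschitz.

A face adjacent to a directed edge has three vertices and two further edges, and these five features are ordered from left to right. To compare two tails with the same directed current edge, read them backwards until they come from different features of a face. We write $X\preceq Y$ if $X$ comes from the left one, or if the tails agree all the way to their roots. Given two continuations from the current edge, the first \emph{passes to the right} of the second if they use the same steps for a while, possibly none, and then in a common face the link of the first ends weakly to the right of the link of the second.

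\begin{lemma}\label{lem:exchange}
Let $X\preceq Y$. Suppose that a nominal walk of $X$ has a continuation $\xi$ that passes to the right of the continuation $\xi'$ of a nominal walk of $Y$. Then there are a nominal walk of $X$ that continues with the type and endpoint of $\xi'$, and one of $Y$ that continues with those of $\xi$, whose total nominal cost is no greater. The same holds for two walks that start on the current edge, if the first starts to the left of the second.
\end{lemma}
\begin{proof}
Consider the common edges, from the place where the tails join to the face where $\xi$ passes to the right. On each of them give the left joint to $X$ and the right joint to $Y$. Then continue $X$ as $\xi'$ and $Y$ as $\xi$. In every face the quadrangle inequality applies, and the total toll is unchanged.
\end{proof}

Nodes are pruned by \emph{contests}. A node that enters a contest has a \emph{key}, a \emph{value}, a left child and a right child. For each key we remember the \emph{holder}, the node with the least value so far, even after it is deleted. A newcomer is compared with the holder and replaces it if its value is smaller. In each comparison, the loser $X$ loses its right child if $X\preceq Y$ and its left child if $Y\preceq X$, where $Y$ is the winner. A lost child is deleted with all its descendants. Nodes that have not been deleted are \emph{living}.

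\subsection{Waves}

Every vertex keeps the best label offered to it so far, together with the corresponding history. Initially $s$ receives the label $0$. Labels are updated at the end of each round. When the label of $v$ improves, the waves rooted at $v$ and their descendants are deleted. Labels of other vertices are not regarded as descendants. For each face at $v$ of finite weight, we then create a wave on each of its three edges, and in the next round we offer labels to its other two vertices by direct links.

Each round processes the living waves created in the previous round. Let $X$ be such a wave, about to enter the face $f$ through the edge $e$.

\medskip\noindent\textbf{(W1) Offers.} Offer each vertex of $f$ the least nominal cost of reaching it by one more link.

\medskip\noindent\textbf{(W2) Steps.} The children of $X$ take the two steps through $f$. The wave enters a contest whose key is the directed edge $e$ and whose value is the least nominal cost of reaching the opposite vertex of $f$ by one more link. If $X$ becomes the holder, then \emph{all} living waves already processed with this key are compared with it.

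\medskip\noindent\textbf{(W3) Births.} For each endpoint $u$ of $e$, compute
\[
\lambda=\min_a\,[D_X(a)-w(f)\|a-u\|],
\]
and add $\zeta$ if a reflection moving away from $u$ is clockwise. We represent this reflection by a tail with the artificial root $u$ and the label $\lambda$. Its first link runs along $e$ in $f$ and pays no toll at $u$, and the tail then crosses $e$ back. We describe the case in which $u$ is the left endpoint for this crossing; the other case is its mirror image.

Let $\rho$ be the reversed sleeve of $X$. Take the longest prefix of $\rho$ whose faces are heavier than $f$, and cut it greedily into longest words. Keep the first $Q$ words, where $Q=O(\log\Lambda)$ exceeds the bound in Lemma~\ref{lem:stem}. Write the kept part as canonical words $\omega_1\cdots\omega_m$. For each $i$ create a beam that has been advanced through $\omega_1\cdots\omega_{i-1}$ and is in the mode $\mathrm{Right}^*(\omega_i)$. Advancing and modes are defined below.

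If all of $\rho$ was kept and the face of the first link of $X$ is also heavier than $f$, we do one more thing. We advance through all of $\rho$, and in that face we go to each feature to the right of the root of $X$: a vertex is offered a label, and an edge receives a new beam.

The beams created here are called \emph{initial}, and they are descendants of $X$. Their tails and modes, apart from the label, depend only on $e$, $u$, and the last $S=2nQ+1$ steps of $X$, or its whole tail if it has fewer steps. These data form the \emph{birth key}. A birth is carried out only if $\lambda$ is the smallest value seen so far for its key, and then the beams of the previous birth with that key are deleted.

\subsection{Beams}

A beam $X$ stores an interval $I=[a_1,a_2]$ of its current edge and an affine function $\phi$ on $I$ that approximates $D_X$. At birth, $I$ is the whole trimmed edge and $\phi=D_X$.

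\medskip\noindent\textbf{Advancing through a canonical word.} Let $g(y)=\min_{x\in I}[\phi(x)+F(x,y)]$ plus the tolls of the word, and let $p$ be the slope of $\phi$. Call a point $y$ of the last edge \emph{left-bound} if it is the left end, or if forcing the route through $a_1$ or through $L_{j_L(p)}$ raises the computed value of $g(y)$ by at most $\tau$. Define \emph{right-bound} symmetrically.

By binary search, find a point $y_1$ that is not left-bound but lies at most $\delta/W$ to the right of a left-bound point. Find $y_2$ symmetrically. The new interval is $[y_1,y_2]$, and the new $\phi$ interpolates the computed values $g(y_1)$ and $g(y_2)$. The beam is discarded if the right end is left-bound, the left end is right-bound, $y_1\ge y_2$, or the new slope exceeds $2W$ in absolute value. Since $D_X$ is convex, every beam satisfies $\phi\ge D_X-E$ on $I$.

\medskip\noindent\textbf{Modes.} A continuation either \emph{traverses} a word $\omega$, or \emph{leaves} it to the left or to the right by going to another feature in one of its faces. The modes of a beam perform a binary search for this event. In the table, $\omega_1$ and $\omega_2$ are the halves of $\omega$, and $L(\omega)$ and $R(\omega)$ are the ends of the trimmed last edge of $\omega$.

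\begin{center}\small
\begin{tabular}{llll}
\toprule
Mode & Probe & Left child & Right child\\
\midrule
$\mathrm{Try}(\omega)$ & $L(\omega)$ & $\mathrm{Left}(\omega)$ & $\mathrm{Try}'(\omega)$\\
$\mathrm{Try}'(\omega)$ & $R(\omega)$ & advance through $\omega$; try the next word & $\mathrm{Right}(\omega)$\\
$\mathrm{Left}(\omega)$ & $L(\omega_1)$ & $\mathrm{Left}(\omega_1)$ & advance through $\omega_1$; $\mathrm{Left}(\omega_2)$\\
$\mathrm{Right}(\omega)$ & $R(\omega_1)$ & advance through $\omega_1$; $\mathrm{Right}(\omega_2)$ & $\mathrm{Right}(\omega_1)$\\
\bottomrule
\end{tabular}
\end{center}

The left child accounts for the continuations that pass to the left of the routes to the probe, and the right child for the others. If $\omega$ is a single step, a beam in the mode $\mathrm{Left}(\omega)$ does not probe. It offers labels, computed from $\phi$, to the vertices to the left of the last edge of $\omega$, and it advances to the third edge of the face if that edge is on the left. The mode $\mathrm{Right}(\omega)$ is symmetric. The starred modes behave like the unstarred ones and stay starred until the beam leaves the word.

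\medskip\noindent\textbf{Probing.} For the probe $z$, compute $v=\min_{x\in I}[\phi(x)+F(x,z)]$ plus tolls. If forcing $x=a_1$ raises this by at most $\tau$, the beam has only its right child. Otherwise, if forcing $x=a_2$ does, it has only its left child. Otherwise it enters a contest with value $v$, whose key is its mode together with $\omega$. Starred and unstarred modes are different keys.

\medskip\noindent\textbf{Predicting.} Once a beam has left $\rho$, it maintains a \emph{phrase}, initially empty, which is a word formed by its most recent steps. Its \emph{prediction} is the path in the trie that starts at the phrase and always moves to the child with the larger subtree, until it reaches a leaf. The beam tries the canonical words of the prediction in order. At the leaf it starts a new empty phrase. If it takes a step that differs from the prediction, it appends the step to its phrase when the result is a word, and otherwise starts a new phrase with this step. It then predicts again.

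\medskip
Every $n$-th round processes each waiting beam once. This completes the description of the algorithm.

\subsection{Correctness}

We assume that Lemma~\ref{lem:unique} holds and that all minimizations succeed. The formula for $\lambda$ allows a beam to leave $e$ before the point where the wave arrived, so a nominal cost might seem too low. The next lemma shows that this does no harm.

Call a nominal walk \emph{legitimate} if it belongs to a wave, or if it belongs to a beam and leaves $\rho$ as prescribed in (W3). This means that it leaves the kept part to the right, or, in the additional case of (W3), goes to the right of the root of the wave. Every offer comes from a legitimate nominal walk.

\begin{lemma}\label{lem:sound}
Let a legitimate nominal walk end at $t$ with nominal cost $c$. If its history and continuation do not form the type of $\pi^*$, then $c>\OPT+\Delta-E$. If it has a joint at an end of a trimmed edge, then $c>\OPT+\eta/2-E$.
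\end{lemma}
\begin{proof}
We claim that there is either a walk from $s$ with the same type, the same joints after the root, and cost at most $c+E$, or a walk from $s$ of cost at most $c+E-\eta$. The lemma then follows from Lemmas~\ref{lem:unique} and~\ref{lem:basic}(a).

We remove the roots one at a time, from last to first. Up to the errors counted in $E$, the label of a vertex is at least the nominal cost of a legitimate nominal walk to it, and we substitute that walk. It remains to treat an artificial root $u$. Let $a$ attain $\lambda$ in (W3), let $\gamma$ be a nominal walk of the wave that attains $D_X(a)$, and let the nominal walk of the beam cross $e$ at $x$.

If $x\ge a$, then $\gamma$ followed by the reflection from $a$ to $x$ has the required cost and type. If $x<a$, the outgoing walk starts to the left of $\gamma$ and separates from it to the right. So the two intersect at a point $y$, and all faces between $e$ and $y$ are heavier than $f$. The parts from $y$ to $a$ and from $x$ to $y$ thus have total weighted length at least $w(f)\|a-x\|$. This is exactly the amount subtracted in the nominal cost. A shortcut at $y$ therefore costs no more than the nominal cost, and it also saves at least $\eta$ in tolls.
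\end{proof}

The \emph{nodes of $\pi^*$} are those whose history is a prefix of the type of $\pi^*$ and whose mode accounts for the way $\pi^*$ continues. We follow them by induction along $\pi^*$. For each of them, $\pi^*$ is a legitimate nominal walk of nominal cost at most $\OPT+E$.

For a beam $X$ of $\pi^*$, let $y^*$ be the joint of $\pi^*$ on the current edge. Let $T(y)$ be the least nominal cost of a walk that passes through $y$, follows the type of $\pi^*$ to the end of the leg, and then follows $\pi^*$. The function $T$ is convex and $2W$-Lipschitz, and $T(y^*)\le\OPT+E$.

\begin{lemma}\label{lem:beam}
A beam $X$ of $\pi^*$ is never discarded while advancing. It satisfies $y^*\in I$ and $|\phi-D_X|\le E$ on $I$, and $T\ge\OPT+\eta/4$ at both ends of $I$.
\end{lemma}
\begin{proof}
At birth these properties hold with the margin $m=\eta/2-E$ in place of $\eta/4$, by Lemma~\ref{lem:sound}. We show that an advance decreases $m$ by $O(\tau)$ and increases the error of $\phi$ by $O(\delta)$. This suffices, since there are $\tO(R)$ advances. Primes refer to the new edge. By convexity, $T\ge\OPT+m$ everywhere outside $I$.

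We claim that a left-bound point $y$ lies to the left of the new joint $y^{*\prime}$ and has $T'(y)\ge\OPT+m-O(\tau)$. For the left end of the edge this follows from Lemma~\ref{lem:sound}. Otherwise, some route $\gamma$ through $a_1$ or $L_{j_L(p)}$ attains $g(y)$ within $O(\tau)$. Every nominal walk of the type of $\pi^*$ through that point costs at least $\OPT+m$.

If $y\ge y^{*\prime}$, then $\gamma\vee\pi^*$ goes from $I$ to $y$ and costs at least $g(y)$. By Observation~\ref{obs:sub}, $\gamma\wedge\pi^*$ costs at most $O(\tau)$ more than $\pi^*$ and passes through the forced point, a contradiction. Next, a walk attaining $T'(y)$ either crosses the old edge outside $I$, or it can be rerouted along $\gamma$ at an extra cost of $O(\tau)$. In both cases the bound on $T'(y)$ follows. This proves the claim, and the symmetric claim holds for right-bound points.

By the Lipschitz bound, $y_1<y^{*\prime}<y_2$, and both $y_1$ and $y_2$ have margin $m-O(\tau)$. By the claim, neither is left-bound or right-bound. By Lemma~\ref{lem:cert}, their minimizing routes start in the interior of $I$ and have no contact. By Observation~\ref{obs:snell}, $g$ has the same subgradient at $y_1$ and $y_2$, so it is affine between them.

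It remains to compare $g$ with $D'$. For $y=y_1,y_2$, starting at an end of $I$ costs more than $\tau-2\delta>2E$ extra. Hence the convex function $D_X(x)+F(x,y)$ attains its minimum in $I$. By Observation~\ref{obs:sub}, the same is true for every $y$ between them. So on $[y_1,y_2]$ the difference $|g-D'|$ is at most the old error. Finally, $y_2-y_1=\Omega(\eta/W)$ and $D'$ is $W$-Lipschitz, so the new slope is at most $2W$ in absolute value.
\end{proof}

\begin{lemma}\label{lem:survive}
No node of $\pi^*$ is lost. Within $R$ rounds, $t$ receives a final label that is within $E$ of $\OPT$ and whose history is the type of $\pi^*$.
\end{lemma}
\begin{proof}
The children and offers of a node, and the initial beams of a birth, account for disjoint sets of continuations. Also, a line of descendants never repeats a key without advancing. Hence no offer is made twice with the same history, and distinct nodes with the same key have distinct histories. We examine every way in which $\pi^*$ could be lost.

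\emph{Labels.} Suppose that a vertex of $\pi^*$ receives an offer, with another history, that is no larger than the offer made by $\pi^*$. Continuing it along $\pi^*$ gives nominal cost $\OPT+O(E)$, contradicting Lemma~\ref{lem:sound}. So the offer of $\pi^*$ is accepted and never replaced.

\emph{Births.} By Lemma~\ref{lem:basic}(b), the outgoing part of $\pi^*$ stays on one side of the incoming part along the stem and separates from it to that side. By Lemma~\ref{lem:stem}, it is accounted for by (W3). Suppose that another wave with the same birth key has a value $\lambda$ that is no larger. The continuation of $\pi^*$ is legitimate for that birth as well, and again Lemma~\ref{lem:sound} is contradicted.

\emph{Probes without a contest.} Suppose that a beam keeps only its right child, but $\pi^*$ passes to the left. Apply Lemma~\ref{lem:exchange} to the route from $a_1$ to the probe and to $\pi^*$. The resulting route from $y^*$ to the probe costs at least $v-\delta$. Hence $T(a_1)\le\OPT+O(\tau)$, contradicting Lemma~\ref{lem:beam}. The other case is symmetric.

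\emph{Contests.} Suppose that a node $X$ of $\pi^*$ loses to $Y$, that $X\preceq Y$, and that $\pi^*$ needs the right child. The value of $X$ exceeds the least nominal cost of reaching the probe (for a wave, the opposite vertex) by at most $O(E)$. For a wave this is immediate. For a beam, both ends of $I$ cost more than $2E$ extra, so by Lemma~\ref{lem:beam} and convexity the true minimum is attained in $I$.

The node $Y$ has a nominal walk to the probe that costs at most its value plus $O(E)$. Apply Lemma~\ref{lem:exchange} to $\pi^*$ and this walk. Since the value of $Y$ is no larger than that of $X$, we obtain a nominal walk of $Y$ that continues as $\pi^*$ and costs $\OPT+O(E)$. It is legitimate. This is clear unless the key is starred, and in that case $\omega$ belongs to the kept part for $Y$ and $\pi^*$ leaves $\omega$ on the required side. This contradicts Lemma~\ref{lem:sound}. The case $Y\preceq X$ is symmetric.

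\emph{Number of rounds.} The waves of $\pi^*$ need $O(n^2\log^2\Lambda)$ rounds by Lemma~\ref{lem:parse}. The phrases of its beams form a greedy decomposition into longest words. Since $\calD$ is closed under taking substrings, the greedy decomposition is a shortest one, so there are $O(n\log^2\Lambda)$ phrases. Within a phrase, each wrong prediction at least halves the subtree of the trie, so there are $O(\log n)$ predictions. Each prediction, and each stem, needs $O(\log n)$ moves. The beams thus need $O(n\log^4\Lambda)$ moves, each of which takes at most $n$ rounds.
\end{proof}

\subsection{The Time Complexity}

\begin{lemma}\label{lem:count}
Each round processes $O(n)$ waves, and at any time $\tO(n^2)$ beams are waiting.
\end{lemma}
\begin{proof}
The living waves form a forest with $O(n)$ trees. Only the holder of a key can have two living children, and waves have $O(n)$ keys. So the forest has $O(n)$ leaves, and $O(n)$ nodes at each depth.

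Let $P(\ell)$ be the number of distinct strings of $\ell$ steps that occur in the sleeves of living waves. Consider such a string, ending at the directed edge $e$. If it is not a suffix of the sleeve of the holder of $e$, then all waves whose sleeves end with it lie on the same side of that holder in the order $\preceq$. By (W2), their living children all take the same step. So at most one string per directed edge has two extensions, and $P(\ell+1)\le P(\ell)+O(n)$. Hence $P(S)=O(nS)$.

There are also $O(nS)$ living waves with fewer than $S$ steps. The living waves therefore have $O(nS)=\tO(n^2)$ distinct birth keys. Each key has at most one living birth, with $\tO(1)$ initial beams. In the forest of living beams, only holders have two living children, and beams have $O(n^2)$ keys. So this forest has $\tO(n^2)$ leaves.
\end{proof}

By Lemma~\ref{lem:count}, there are $O(nR)$ waves and $\tO(nR)$ initial beams in total, and $(R/n)\cdot\tO(n^2)$ beams are processed. We show that each node takes $\tO(1)$ amortized time.

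A beam only queries the preprocessed canonical words. For waves we build further structures. If a wave is processed in a round divisible by $2^j$ and has at least $2^j$ steps, we apply Theorem~\ref{thm:sleeve} to its last $2^j$ steps. The two halves were built by the wave itself and by one of its ancestors. For each $j$ this takes $(R/2^j)\cdot O(n)\cdot\tO(2^j)=\tO(nR)$ time. The sleeve of every wave is then a concatenation of $O(\log R)$ built sleeves, so Fact~\ref{fact:opt} performs the minimizations in (W1)--(W3) in $\tO(1)$ time.

Every node stores jump pointers to its ancestors, with string fingerprints and minimum face weights. Comparing two tails, computing a birth key, and finding the kept words of $\rho$ then take $\tO(1)$ time by binary search. For (W2), we keep the waves of each key that have a left child, and those that have a right child, in two search trees ordered by $\preceq$. The lost children are found at the ends of these trees, and each deletion is charged to the creation of the node. Including the preprocessing, the total time is $\tO(nR+n^3)=\tO(n^3)$.

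\subsection{Wrapping Things Up}

The algorithm does not depend on $t$. By a union bound, Lemma~\ref{lem:survive} holds for all reachable vertices $t$ at once, and the other vertices receive no label. By Corollary~\ref{cor:opt}, every final label is within $\eps$ of the distance.

To report a path, we read off the type of $\pi^*$, which has $\tO(n^2)$ links, and apply Theorem~\ref{thm:sleeve} to each of its runs. For each leg, we choose the at most four endpoints of its runs by convex minimization. We then fix the middle point of each canonical subsleeve, from the top of the tree downwards. Each choice loses $O(\delta)$, so the resulting path has weighted length at most $\OPT+\eps/2\le d(s,t)+\eps$. This takes $\tO(n^2)$ time and completes the proof of Theorem~\ref{thm:main}.

\section{Conclusions}

We have shown that the weighted region problem can be solved in $\tO(n^3)$ time, which is less than the worst-case size of its shortest path map. A single shortest path can have $\Omega(n^2)$ segments, so the natural next goal is $\tO(n^2)$. Our method does not reach it, because both the waves and the beams cost $n^3$. It would also be interesting to remove the randomization, and to allow a different norm in each face. In that setting the shortcut arguments of Lemmas~\ref{lem:parse} and~\ref{lem:stem} no longer apply.

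\end{document}
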